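\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{mainresult}[theorem]{Main Result}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Prime Numbers in Many Bases: Tensorized Digital Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the digits of prime numbers in several bases at once. Reading an integer through its digits turns a sequence into a tensor, and exponentials of digit sums, as well as automatic sequences, turn into tensor trains of bounded rank. We bound the sum over primes of a product of such tensor trains, taken in different bases, by a box norm of one factor on one short window of digits.

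It follows that the digit sums of primes in any finite set of distinct bases are jointly equidistributed in residue classes, apart from the obvious congruence obstructions, with a power saving. This was known for two coprime bases, without a power saving. It also follows that the M\"obius function is orthogonal to every finite product of automatic sequences.

The estimate holds in short intervals. We use this to prove that infinitely many primes have the same sum of digits in base $2$ and in base $3$, which answers a question of Spiegelhofer.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Digits of Prime Numbers}

We develop a way of estimating sums over primes whose terms depend on the digits in several bases. Our guiding example is the sum $s_b(x)$ of the digits of $x$ in base $b\ge2$.

Much of this subject goes back to problems posed by Gelfond \cite{Gel}. One of them asks for the joint distribution, in residue classes, of the digit sums of an integer in coprime bases. It was solved by B\'esineau \cite{Bes}, and with a power saving by Kim \cite{Kim}. Another asks for the distribution of $s_b(p)$ as $p$ runs over the primes. It was solved by Mauduit and Rivat \cite{MR}. The case of one base is now well understood: there is a local limit theorem for $s_b(p)$ \cite{DMR09}, and M\"ullner \cite{Mul} proved M\"obius orthogonality for all automatic sequences, together with a prime number theorem for a large class of them.

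\subsection{Several Bases}

Far less is known when the two problems are combined. Drmota, Mauduit and Rivat \cite{DMR20} treated primes in \emph{two coprime} bases, with an error term $X\exp(-c\log X/\log\log X)$. To our knowledge, this is the best result to date. Three bases, such as $2$, $3$ and $5$, have remained out of reach, and so have pairs such as $2$ and $10$. Prime number theorems in several bases also come up in recent work on learning the M\"obius function \cite{Poz}.

A related question concerns \emph{collisions}, that is, solutions of $s_2(x)=s_3(x)$. These are rare, since the two sides are typically close to $0.72\log x$ and $0.91\log x$. The ratio $s_3(x)/s_2(x)$ is dense in the positive reals \cite{BST}, and Spiegelhofer \cite{Sp23} proved that there are at least $X^{\log3/\log4-o(1)}$ collisions up to $X$. See \cite{DS} for further results on the pair $(s_2,s_3)$. One of the open problems in \cite{Sp23} is to show that infinitely many collisions are prime.

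\subsection{Tensor Trains}

A function of one variable can be regarded as a function of the digits of that variable. This \emph{tensorization} originates in numerical linear algebra \cite{Ose}. Ali and Nouy \cite{AN} made it the basis of an approximation theory. They describe the ranks of the resulting tensor train through partial evaluations: a rank is the dimension of the span of the pieces of the function on $b$-adic intervals of a given length.

We apply this description to sequences. A sequence of low rank is a short sum of products, in which each factor sees only a short block of digits. Such a factor is a step function of a single fractional part $\{x/b^\nu\}$. Once all sequences are written in this form, adding a base merely adds some factors.

\subsection{Fourier Transforms vs.\ Box Norms}

The arguments of \cite{MR,DMR20} rest on precise estimates for Fourier transforms of digital functions. We follow instead an idea of Spiegelhofer \cite{Sp20}, developed further in \cite{DMS,DS}. He removes blocks of digits one after another by van der Corput's inequality, with shifts supplied by Diophantine approximation, until a Gowers norm is left. Gowers norms of digital sequences were estimated in \cite{Kon,FK,BKM}.

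Our contribution is to carry out such an elimination inside the bilinear sums of Vaughan's method, for all bases at once. The block that we keep lies at the scale $X^{1/100}$. At this scale the Diophantine information that we need reduces to the fact that a non-zero integer has modulus at least one. As a result, the proof of our main estimate is elementary.

\subsection{Main Results}

Let $e(u)=\exp(2\pi iu)$, and let $\|u\|$ be the distance from $u$ to $\Z$. Let $\Lambda$ and $\mu$ be the von Mangoldt and M\"obius functions. The general estimate for tensor trains is Theorem~\ref{thm:main}. Its first consequence is proved in Section~\ref{sec:digitsums}.

\begin{mainresult}\label{mr:joint}
Let $b_1,\dots,b_t\ge2$ be distinct integers and $D\in\N$. There is $c>0$ such that, uniformly in $\alpha_1,\dots,\alpha_t\in\R$, in real polynomials $\varphi$ of degree at most $D$, and in $f\in\{\Lambda,\mu\}$,
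\begin{equation}\label{eq:expsum}
\sum_{x\le X}f(x)\,e\Big(\varphi(x)+\sum_{i=1}^t\alpha_is_{b_i}(x)\Big)
\ll X^{1-c\max_i\|(b_i-1)\alpha_i\|^2}(\log X)^4 .
\end{equation}
Moreover, let $q_1,\dots,q_t\in\N$ and $g_i=\gcd(q_i,b_i-1)$. There is $c'>0$ such that, for all integers $a_i$,
\[
\#\{p\le X: s_{b_i}(p)\equiv a_i \bmod q_i\ \ \forall i\}
=\prod_{i=1}^t\frac{g_i}{q_i}\cdot\#\{p\le X: p\equiv a_i\bmod g_i\ \ \forall i\}+O(X^{1-c'}).
\]
\end{mainresult}

The congruences on the right are forced by $s_b(x)\equiv x\bmod (b-1)$. Theorem~\ref{thm:additive} extends the estimate to all the functions considered in \cite{DMR20}. For sequences of higher rank we obtain Theorem~\ref{thm:automatic}, which contains the following statement.

\begin{mainresult}\label{mr:auto}
If $F_1,\dots,F_t$ are complex automatic sequences in arbitrary bases, then
\[
\sum_{x\le X}\mu(x)F_1(x)\cdots F_t(x)=o(X).
\]
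\end{mainresult}

Finally, in Section~\ref{sec:collisions} we find prime collisions, with the exponent that \cite{Sp23} obtains for integers.

\begin{mainresult}\label{mr:collisions}
Let $v\in\Z$ and $\epsilon>0$. For all large $X$,
\[
\#\{p\le X: s_2(p)-s_3(p)=v\}\ge X^{\log3/\log4-\epsilon}.
\]
In particular, $s_2(p)=s_3(p)$ for infinitely many primes $p$.
\end{mainresult}

\subsection{Outline}

Section~\ref{sec:tensor} introduces ranks and window norms of sequences. Section~\ref{sec:primes} contains the estimate for sums over primes and its first consequences. Section~\ref{sec:collisions} treats collisions. In Section~\ref{sec:role} we comment on the method and its limits. The longer proofs are collected in the appendices.

\section{Tensorization of Sequences}\label{sec:tensor}

We first split a sequence of low rank into blocks. We then introduce a measure of the randomness of a single block and estimate it in two cases. A function is \emph{$1$-bounded} if its modulus is at most one, and $[R]=\{0,\dots,R-1\}$.

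\subsection{Ranks and Blocks}

The tensorization of $F:\N_0\to\C$ in base $b$ at level $n$ is the tensor
\[
(\varepsilon_0,\dots,\varepsilon_{n-1})\mapsto F\Big(\sum_{j<n}\varepsilon_jb^j\Big),\qquad \varepsilon_j\in[b].
\]
Separating the first $\nu$ digits from the others gives a matrix, called an \emph{unfolding}. Its columns are pieces of $F$ of length $b^\nu$. As in \cite{AN}, the ranks can thus be read off from these pieces.

\begin{definition}[$b$-rank]
The $b$-rank of $F:\N_0\to\C$ is
\[
\sup_{\nu\ge0}\ \dim\operatorname{span}\big\{F(b^\nu j+\cdot)|_{[b^\nu]}: j\in\N_0\big\}.
\]
\end{definition}

\begin{example}
A function $\psi:\N_0\to\R$ is \emph{strongly $b$-additive} if $\psi(0)=0$ and $\psi(bx+y)=\psi(x)+\psi(y)$ for $x\in\N_0$ and $y\in[b]$. Then $e(\psi)$ has $b$-rank one. This applies to $\psi=\alpha s_b$.

A sequence is \emph{$b$-automatic} if it is computed by a finite automaton that reads the digits in base $b$, starting with the most significant one and ignoring leading zeros. The piece $F(b^\nu j+\cdot)|_{[b^\nu]}$ depends only on the state reached after reading $j$. Hence the $b$-rank is at most the number of states.
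\end{example}

\begin{lemma}[Block Factorization]\label{lem:blocks}
Let $F$ be $1$-bounded and of $b$-rank at most $r$. Let $0=\nu_0<\dots<\nu_{k+1}=n$ and $0\le l_0\le k$. On $[b^n]$, the sequence $F$ is a sum of at most $r^k$ products
\[
\prod_{l=0}^k g_l\big(\fl{x/b^{\nu_l}}\bmod b^{\nu_{l+1}-\nu_l}\big)
\]
with $1$-bounded $g_l$. In each product, $g_{l_0}(y)=F(x^*+b^{\nu_{l_0}}y)$ for some $x^*\in\N_0$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:A}. \end{proof}

\subsection{Window Norms}

The \emph{box norm} of a tensor $T:[R]^d\to\C$ is given by
\[
\|T\|_\Box^{2^d}=\E_{h^0,h^1\in[R]^d}\prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}\,T(h_1^{\omega_1},\dots,h_d^{\omega_d}),
\]
where $\mathcal C$ is complex conjugation. If $a_1,\dots,a_d$ are $1$-bounded and $a_i$ does not depend on $h_i$, then $d$ applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:box}
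\big|\E_{h\in[R]^d}\,T(h)\,a_1(h)\cdots a_d(h)\big|\le\|T\|_\Box ,
\end{equation}
see \cite[Appendix B]{GT}.

\begin{definition}[Window Norm]
For $F:\N_0\to\C$ and $Q,R,d\in\N$, put
\[
\Omega_d(F;Q,R)=\sup_{x\in\N_0}\big\|F(x+Q(h_1+\dots+h_d))\big\|_\Box,\qquad h\in[R]^d .
\]
\end{definition}

For a strongly $b$-additive function $\psi$, put
\[
\delta(\psi)=\max_{1\le y\le b}\|\psi(y)-\psi(y-1)-\psi(1)\|.
\]
This vanishes exactly when $e(\psi(x))=e(\theta x)$ for some $\theta$ with $(b-1)\theta\in\Z$. We have $\delta(\alpha s_b)=\|(b-1)\alpha\|$. The next lemma is a version of the uniformity estimates of \cite{Kon,FK}. We give a direct proof because we need the dependence on $\delta(\psi)$.

\begin{lemma}[Windows of Additive Functions]\label{lem:additive}
Let $\psi$ be strongly $b$-additive, and let $Q,R$ be powers of $b$. Then $\Omega_d(e(\psi);Q,R)\ll R^{-c\,\delta(\psi)^2}$, where $c>0$ and the implied constant depend only on $b$ and $d$.
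\end{lemma}
\begin{proof} See Appendix~\ref{app:A}. \end{proof}

For finitely supported $g:\Z\to\C$ and $d\ge2$, the Gowers norm is given by
\[
\|g\|_{U^d}^{2^d}=\sum_{x\in\Z,\ h\in\Z^d}\ \prod_{\omega\in\{0,1\}^d}\mathcal C^{|\omega|}g(x+\omega\cdot h).
\]
A sequence $F$ is \emph{highly uniform} if for each $d\ge2$ there is $c>0$ with $\|F\one_{[N]}\|_{U^d}\ll N^{(d+1)/2^d-c}$.

\begin{lemma}[Windows of Automatic Sequences]\label{lem:autowindow}
Let $F$ be $b$-automatic and highly uniform, and let $d\ge2$. There is $c>0$ such that $\Omega_d(F;Q,R)\ll R^{-c}$ for all powers $Q,R$ of $b$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:A}. \end{proof}

\section{Tensor Trains and Their Sums over Primes}\label{sec:primes}

From now on $X$ is large, $L=\log X$, and $I\subset(X,2X]$ is an interval of $H\ge X^{3/4}$ integers. We write $m\sim M$ for $M<m\le2M$. We recall the reduction to bilinear sums, estimate these for products of blocks, and then draw the consequences.

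\subsection{Sums of Type I and Type II}

\begin{lemma}[Vaughan's Method]\label{lem:vaughan}
Let $\Phi:\Z\to\C$ be $1$-bounded and $\Delta>0$. Suppose that for every subinterval $I'\subset I$ the function $\Phi'=\Phi\one_{I'}$ satisfies
\begin{alignat}{2}
\sum_{m\sim M}\Big|\sum_k\Phi'(mk)\Big|&\le\Delta H, &\qquad& \tfrac12\le M\le X^{2/3},\label{eq:typeI}\\
\sum_{m,m'\sim M}\Big|\sum_k\Phi'(mk)\overline{\Phi'(m'k)}\Big|&\le\Delta\frac{MH^2}{X}, && X^{1/3}\le M\le 2X^{2/3}.\label{eq:typeII}
\end{alignat}
Then $\sum_{x\in I'}f(x)\Phi(x)\ll HL^4\Delta^{1/2}$ for $f\in\{\Lambda,\mu\}$ and every subinterval $I'\subset I$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:B}. \end{proof}

Each inner sum has $O(H/M)$ non-zero terms. If $mk,m'k\in I$, then $k>X/(2M)$. So only pairs with
\begin{equation}\label{eq:close}
|m-m'|\le M':=2MH/X
\end{equation}
contribute to \eqref{eq:typeII}.

\subsection{Elementary Products}

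Fix $D\in\N$ and bases $b=b_1,b_2,\dots,b_t$ such that $b$ is multiplicatively independent of each of the others, that is, $\log b_i/\log b$ is irrational for $i\ge2$. Implied constants may depend on these data.

The \emph{height} of a positive rational number is the larger of its numerator and denominator in lowest terms. For $i\ge2$, the vectors of prime exponents of $b$ and $b_i$ are linearly independent. Hence some prime occurs in $b_i^{\nu'}/b^\nu$ with an exponent of modulus $\gg\nu$. So there is $\kappa\in(0,1]$ such that
\begin{equation}\label{eq:height}
b_i^{\nu'}/b^{\nu}\ \text{ has height at least }\ b^{\kappa\nu}\qquad(i\ge2,\ \nu,\nu'\in\N_0).
\end{equation}
We put
\[
\gamma=\kappa/20000,\qquad J_0=t(\lceil1/\gamma\rceil+2),\qquad d=2J_0+D+1 .
\]
Let $Q$ and $R$ be the largest powers of $b$ with $Q\le X^{1/100}$ and $R\le X^\gamma$. Then
\begin{equation}\label{eq:sizes}
R^{100}\le Q^\kappa\le Q .
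\end{equation}
Let $F_i$ be $1$-bounded and of $b_i$-rank at most $r$, and let $\varphi$ be a real polynomial of degree at most $D$. We abbreviate $\Omega=\Omega_d(F_1;Q,R)$.

\begin{definition}[Elementary Product]
A \emph{block} in base $b_i$ is a pair $(B,P)$ of powers of $b_i$ with $1\le B<P\le\min\{H,BR^2\}$. The \emph{window} is the block $(B_0,P_0)=(Q,QR^2)$. An \emph{elementary product} is a function on $\Z$ of the form
\[
\Phi=e(\varphi)\,\phi_0\phi_1\cdots\phi_J,\qquad 1\le J\le J_0,
\]
with the following properties.
\begin{enumerate}
\item[(i)] $\phi_0(x)=F_1\big(x^*+Q(\fl{x/Q}\bmod R^2)\big)$ for some $x^*\in\N_0$.
\item[(ii)] For $j\ge1$, $\phi_j(x)$ is a $1$-bounded function of $\fl{x/B_j}\bmod(P_j/B_j)$, where $(B_j,P_j)$ is a block in one of the bases. If this base is $b$, then $P_j\le Q$ or $B_j\ge P_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:reduce}
The interval $I$ splits into $O(1)$ subintervals, on each of which $e(\varphi)F_1\cdots F_t$ is a sum of at most $r^{J_0+1}$ elementary products.
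\end{lemma}
\begin{proof}
Let $b_i^{n_i}\le H<b_i^{n_i+1}$. Cut the digit positions below $n_i$ into blocks, one of which is the window when $i=1$. Apart from the window, $\lceil 1/\gamma\rceil+2$ blocks suffice in each base. The positions from $n_i$ upwards form one more group. Now apply Lemma~\ref{lem:blocks} to each $F_i$. The factors belonging to the top groups are functions of $\fl{x/b_i^{n_i}}$, so they are constant on each of $O(1)$ subintervals of $I$. These constants can be absorbed into $\phi_1$.
\end{proof}

\subsection{Isolating the Window}

Fix an elementary product $\Phi$ and $\frac12\le M\le2X^{2/3}$, and put $Z=\fl{H/(2MR)}$. Call an integer $y$ \emph{$j$-null} if it is congruent modulo $P_j$ to an integer of modulus at most $B_j/R$. Adding such an integer rarely changes $\phi_j$. Note that $y$ is $j$-null whenever $\|y/P_j\|\le R^{-3}$. We look for shifts that leave a given factor unchanged and move the window by a prescribed amount.

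\begin{definition}[Admissible Multipliers]
An integer $m\sim M$ is \emph{admissible} if, for all $1\le j\le J$ and $h\in[R]$, there is an integer $|z|<Z$ such that $mz-Qh$ is $0$-null and $mz$ is $j$-null.

A pair $m,m'\sim M$ is \emph{admissible} if $m$ is admissible and, for all $0\le j\le J$ and $h\in[R]$, there is an integer $|z|<Z$ such that $mz-Qh$ is $0$-null and $m'z$ is $j$-null.
\end{definition}

\begin{proposition}[Most Multipliers are Admissible]\label{prop:admissible}
The number of integers $m\sim M$ that are not admissible is $O(M/R)$. If $M\ge X^{1/3}$, the number of pairs $m,m'\sim M$ that satisfy \eqref{eq:close} and are not admissible is $O(MM'/R)$.
\end{proposition}
\begin{proof} See Appendix~\ref{app:B}. \end{proof}

\begin{proposition}[Isolation]\label{prop:isolate}
Let $I'\subset I$ be an interval and $\Phi'=\Phi\one_{I'}$. There are numbers $N(m)\ge0$ with $\sum_mN(m)\ll HR^{-1/2}$ such that
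\begin{alignat*}{2}
\sum_k\Phi'(mk)&\ll \frac HM\,\Omega+N(m) &\qquad&\text{if $m$ is admissible},\\
\sum_k\Phi'(mk)\overline{\Phi'(m'k)}&\ll \frac HM\,\Omega+N(m)+N(m') &&\text{if $(m,m')$ is admissible}.
\end{alignat*}
\end{proposition}
\begin{proof} See Appendix~\ref{app:B}. \end{proof}

Together these give our general estimate.

\begin{theorem}[Tensor Trains over Primes]\label{thm:main}
Let $b_1$ be multiplicatively independent of each of $b_2,\dots,b_t$, and let $J_0,d,Q,R$ be as above. Let $F_i$ be $1$-bounded and of $b_i$-rank at most $r$, and let $\varphi$ be a real polynomial of degree at most $D$. For every interval $I\subset(X,2X]$ of $H\ge X^{3/4}$ integers and $f\in\{\Lambda,\mu\}$,
\[
\sum_{x\in I}f(x)\,e(\varphi(x))\,F_1(x)\cdots F_t(x)\ll r^{J_0+1}HL^4\big(\Omega_d(F_1;Q,R)+R^{-1/2}\big)^{1/2}.
\]
The implied constant depends only on the bases and on $D$.
\end{theorem}
\begin{proof}
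By Lemmas~\ref{lem:vaughan} and~\ref{lem:reduce}, it is enough to verify \eqref{eq:typeI} and \eqref{eq:typeII} for an elementary product, with $\Delta\ll\Omega+R^{-1/2}$. We use Proposition~\ref{prop:isolate} for the admissible multipliers and the bound $O(H/M)$ for the others. By Proposition~\ref{prop:admissible}, the sum in \eqref{eq:typeI} is $\ll H\Omega+HR^{-1/2}+H/R$. The sum in \eqref{eq:typeII} is
\[
\ll MM'\cdot\frac HM\Big(\Omega+\frac1R\Big)+M'HR^{-1/2}\ll\frac{MH^2}X\big(\Omega+R^{-1/2}\big).\qedhere
\]
\end{proof}

\subsection{Sums of Digits}\label{sec:digitsums}

\begin{theorem}[Additive Functions over Primes]\label{thm:additive}
Let $b_1,\dots,b_t$ be pairwise multiplicatively independent. Let $\psi_i$ be strongly $b_i$-additive, and put $\delta=\max_i\delta(\psi_i)$. With $I$, $\varphi$ and $f$ as in Theorem~\ref{thm:main},
\[
\sum_{x\in I}f(x)\,e\big(\varphi(x)+\psi_1(x)+\dots+\psi_t(x)\big)\ll HL^4X^{-c\delta^2}.
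\]
The sum over all $x\le X$ is $\ll X^{1-c\delta^2}L^4$. Here $c>0$ and the implied constants depend only on the bases and on $D$.
\end{theorem}
\begin{proof}
Relabel so that $\delta=\delta(\psi_1)$, and combine Theorem~\ref{thm:main} for $r=1$ with Lemma~\ref{lem:additive}. The second claim follows by summing over dyadic intervals.
\end{proof}

Dependent bases are handled by regrouping digits.

\begin{proof}[Proof of Main Result~\ref{mr:joint}]
Partition the bases into classes of multiplicatively dependent ones. The members of one class have the form $b_i=g^{k_i}$ with distinct $k_i$. Let $B$ be a common power of them. The sum $\psi=\sum_i\alpha_is_{b_i}$ over the class is strongly $B$-additive.

If $x$ ends in exactly $\nu$ zeros in base $b$, then $s_b(x)-s_b(x-1)=1-(b-1)\nu$. So for $b_l$ in the class,
\[
\psi(b_l)-\psi(b_l-1)-\psi(1)=-\sum_i\fl{k_l/k_i}\,(b_i-1)\alpha_i .
\]
If the $k_i$ are listed in increasing order, the integer matrix $(\fl{k_l/k_i})$ is triangular with unit diagonal. Therefore $\max_i\|(b_i-1)\alpha_i\|\ll\delta(\psi)$. The bases $B$ of different classes are multiplicatively independent, so Theorem~\ref{thm:additive} gives \eqref{eq:expsum}.

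For the second claim, detect the congruences by characters with $\alpha_i\in q_i^{-1}\Z$. If some $(b_i-1)\alpha_i$ is not an integer, the sum over primes is $O(X^{1-c'})$, by \eqref{eq:expsum} and partial summation. The remaining terms are those with $\alpha_i\in g_i^{-1}\Z$ for all $i$. For these, $e(\alpha_is_{b_i}(p))=e(\alpha_ip)$, and they add up to the main term.
\end{proof}

\subsection{Automatic Sequences}

An automaton is \emph{synchronizing} if some word sends all states to the same state. We use the following theorem of Byszewski, Konieczny and M\"ullner \cite{BKM}. Every $b$-automatic sequence $F:\N_0\to\C$ can be written as
\[
F=F^{\mathrm{str}}+F^{\mathrm{uni}},
\]
where $F^{\mathrm{uni}}$ is highly uniform and $F^{\mathrm{str}}$ is a function of three sequences. One of these is periodic. The other two are computed in base $b$ by synchronizing automata, which start at the most and at the least significant digit, respectively. In particular, both parts are $b$-automatic.

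\begin{theorem}[Automatic Sequences over Primes]\label{thm:automatic}
Let $b_1,\dots,b_t$ be pairwise multiplicatively independent, and let $F_i$ be $b_i$-automatic. There is $c>0$ such that, for $f\in\{\Lambda,\mu\}$,
\[
\sum_{x\le X}f(x)\prod_{i=1}^tF_i(x)=\sum_{x\le X}f(x)\prod_{i=1}^tF_i^{\mathrm{str}}(x)+O(X^{1-c}).
\]
For $f=\mu$, both sums are $o(X)$.
\end{theorem}
\begin{proof}
It suffices to consider $x\in(X,2X]$. Expand the product. Each term with a factor $F_i^{\mathrm{uni}}$ is $O(X^{1-c})$, by Theorem~\ref{thm:main} and Lemma~\ref{lem:autowindow}, after rescaling and relabelling.

Almost all long words contain a given synchronizing word. So for every $\epsilon>0$ there are $q,k\in\N$ with the following property. Outside a set of $\epsilon X$ integers, each $F_i^{\mathrm{str}}(x)$ is determined by $x\bmod q$ and by the $k$ leading digits of $x$ in base $b_i$. These data divide $(X,2X]$ into $O_\epsilon(1)$ progressions of modulus $q$. The sum of $\mu$ over each of them is $o(X)$, by the prime number theorem in progressions.
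\end{proof}

A product of automatic sequences in multiplicatively dependent bases is automatic in a common power of these bases. So Theorem~\ref{thm:automatic} implies Main Result~\ref{mr:auto}.

\section{Prime Collisions}\label{sec:collisions}

We fix the leading digits in such a way that the mean of $s_2-s_3$ becomes bounded. The other digits are controlled by a local limit theorem in short intervals.

\subsection{A Local Limit Theorem}

\begin{definition}[Aligned Interval]
The interval $I$ is \emph{aligned} if, for $b=2$ and $b=3$, there is an integer $n_b$ with $|n_b\log b-\log H|\le L^{1/4}$ such that $y_b=\fl{x/b^{n_b}}$ is constant on $I$. We then put
\[
\mathfrak m=s_2(y_2)+\frac{n_2}2-s_3(y_3)-n_3,\qquad \sigma^2=\frac{n_2}4+\frac{2n_3}3 .
\]
\end{definition}

\begin{proposition}[Local Limit Theorem]\label{prop:llt}
Let $\epsilon>0$, and let $I\subset(X,2X]$ be an aligned interval of $H\ge X^{19/24+\epsilon}$ integers. Uniformly in $I$ and in $v\in\Z$,
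\[
\frac1H\sum_{\substack{x\in I\\ s_2(x)-s_3(x)=v}}\Lambda(x)=\frac1{\sqrt{2\pi\sigma^2}}\exp\Big(-\frac{(v-\mathfrak m)^2}{2\sigma^2}\Big)+o(L^{-1/2}).
\]
\end{proposition}
\begin{proof} See Appendix~\ref{app:C}. \end{proof}

The proof follows the plan of \cite{DMR09}. Large frequencies are handled by Theorem~\ref{thm:additive}. For small frequencies we compare moments, as in \cite{BK,DMR09}, and we separate the two bases by Baker's theorem, as in \cite{Drm}.

\subsection{Choosing the Interval}

\begin{lemma}[Balanced Intervals]\label{lem:interval}
Let $\frac34<\theta<\log3/\log4$. There is a power $G$ of $3$ such that, for $X=G^n$ and all large $n$, some aligned interval $I\subset(X,2X]$ has $H\ge X^{\theta-o(1)}$ and $|\mathfrak m|\le2$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:C}. \end{proof}

The interval starts at a random point of a ternary Cantor set. The idea that such a point has typical binary digits is due to Cassels \cite{Cas}.

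\begin{proof}[Proof of Main Result~\ref{mr:collisions}]
We have $19/24<0.7917$ and $\log3/\log4>0.7924$. Take $\theta$ with $19/24<\theta<\log3/\log4$, and take $I$ from Lemma~\ref{lem:interval}. By Proposition~\ref{prop:llt}, the sum of $\Lambda(x)$ over the $x\in I$ with $s_2(x)-s_3(x)=v$ is $\gg HL^{-1/2}$. Proper prime powers contribute $O(X^{1/2}L)$. So $I$ contains at least $X^{\theta-o(1)}$ primes of the required kind. This holds for all large $X$ in a geometric progression, and $\theta$ can be taken arbitrarily close to $\log3/\log4$.
\end{proof}

\section{The Role of Tensorization}\label{sec:role}

In Theorem~\ref{thm:main}, the sequences $F_2,\dots,F_t$ enter only through their ranks. They need not be self-similar, and nothing is assumed about their Fourier transforms. Low rank allows us to cut them into blocks, and each block is preserved, up to carries, by all shifts that satisfy a single Diophantine inequality. The bases meet only in \eqref{eq:height}, which compares one block with the window. This is why neither the number of bases nor their common factors are an obstacle.

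The price is a very small exponent. Every block costs two applications of the Cauchy--Schwarz inequality, and the constant in Lemma~\ref{lem:additive} decreases rapidly with $d$. For one base, the exponents of \cite{MR} are far better. Also, Main Result~\ref{mr:collisions} is only a lower bound. We do not determine the order of magnitude of the number of prime collisions.

\begin{thebibliography}{99}
\bibitem{AN} M.~Ali and A.~Nouy. Approximation theory of tree tensor networks: tensorized univariate functions -- Part I. arXiv:2007.00118, 2020.
\bibitem{BW} A.~Baker and G.~W\"ustholz. Logarithmic forms and group varieties. \emph{J. Reine Angew. Math.}, 442, 1993.
\bibitem{BK} N.~L. Bassily and I.~K\'atai. Distribution of the values of $q$-additive functions on polynomial sequences. \emph{Acta Math. Hungar.}, 68, 1995.
\bibitem{Bes} J.~B\'esineau. Ind\'ependance statistique d'ensembles li\'es \`a la fonction ``somme des chiffres''. \emph{Acta Arith.}, 20, 1972.
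\bibitem{BST} R.~de la Bret\`eche, T.~Stoll and G.~Tenenbaum. Somme des chiffres et changement de base. \emph{Ann. Inst. Fourier}, 69, 2019.
\bibitem{BKM} J.~Byszewski, J.~Konieczny and C.~M\"ullner. Gowers norms for automatic sequences. \emph{Discrete Anal.}, 2023.
\bibitem{Cas} J.~W.~S. Cassels. On a problem of Steinhaus about normal numbers. \emph{Colloq. Math.}, 7, 1959.
\bibitem{Drm} M.~Drmota. The joint distribution of $q$-additive functions. \emph{Acta Arith.}, 100, 2001.
\bibitem{DMR09} M.~Drmota, C.~Mauduit and J.~Rivat. Primes with an average sum of digits. \emph{Compos. Math.}, 145, 2009.
\bibitem{DMR20} M.~Drmota, C.~Mauduit and J.~Rivat. Prime numbers in two bases. \emph{Duke Math. J.}, 169, 2020.
\bibitem{DMS} M.~Drmota, C.~M\"ullner and L.~Spiegelhofer. Primes as sums of Fibonacci numbers. arXiv:2109.04068, 2021.
\bibitem{DS} M.~Drmota and L.~Spiegelhofer. The joint distribution of binary and ternary digit sums. arXiv:2501.00850, 2025.
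\bibitem{FK} A.~Fan and J.~Konieczny. On uniformity of $q$-multiplicative sequences. \emph{Bull. Lond. Math. Soc.}, 51, 2019.
\bibitem{Gel} A.~O. Gelfond. Sur les nombres qui ont des propri\'et\'es additives et multiplicatives donn\'ees. \emph{Acta Arith.}, 13, 1968.
\bibitem{GoT} S.~A. Goreinov and E.~E. Tyrtyshnikov. The maximal-volume concept in approximation by low-rank matrices. \emph{Contemp. Math.}, 280, 2001.
\bibitem{GT} B.~Green and T.~Tao. Linear equations in primes. \emph{Ann. of Math.}, 171, 2010.
\bibitem{Hux} M.~N. Huxley. On the difference between consecutive primes. \emph{Invent. Math.}, 15, 1972.
\bibitem{IK} H.~Iwaniec and E.~Kowalski. \emph{Analytic Number Theory}. Amer. Math. Soc., 2004.
\bibitem{Kim} D.-H. Kim. On the joint distribution of $q$-additive functions in residue classes. \emph{J. Number Theory}, 74, 1999.
\bibitem{Kon} J.~Konieczny. Gowers norms for the Thue--Morse and Rudin--Shapiro sequences. \emph{Ann. Inst. Fourier}, 69, 2019.
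\bibitem{MR} C.~Mauduit and J.~Rivat. Sur un probl\`eme de Gelfond: la somme des chiffres des nombres premiers. \emph{Ann. of Math.}, 171, 2010.
\bibitem{Mul} C.~M\"ullner. Automatic sequences fulfill the Sarnak conjecture. \emph{Duke Math. J.}, 166, 2017.
\bibitem{Ose} I.~V. Oseledets. Approximation of $2^d\times2^d$ matrices using tensor decomposition. \emph{SIAM J. Matrix Anal. Appl.}, 31, 2010.
\bibitem{Poz} A.~Pozdnyakov. On (not) learning the M\"obius function. arXiv:2604.23427, 2026.
\bibitem{Ram} K.~Ramachandra. Some problems of analytic number theory. \emph{Acta Arith.}, 31, 1976.
\bibitem{Sp20} L.~Spiegelhofer. The level of distribution of the Thue--Morse sequence. \emph{Compos. Math.}, 156, 2020.
\bibitem{Sp23} L.~Spiegelhofer. Collisions of digit sums in bases 2 and 3. \emph{Israel J. Math.}, 258, 2023.
\bibitem{Vaa} J.~D. Vaaler. Some extremal functions in Fourier analysis. \emph{Bull. Amer. Math. Soc.}, 12, 1985.
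\end{thebibliography}

\appendix

\section{Proofs for Section~\ref{sec:tensor}}\label{app:A}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
We use the principle of maximal volume \cite{GoT}. Let $G$ be a non-zero finite matrix of rank $r'\le r$. Choose an $r'\times r'$ submatrix whose determinant has maximal modulus, and let $y_1,\dots,y_{r'}$ index its columns. The corresponding columns of $G$ span the column space. By Cramer's rule,
\[
G(x,y)=\sum_{i=1}^{r'}G(x,y_i)\,v_i(y)\qquad\text{with }|v_i|\le1 .
\]
Apply this to the unfolding in which $y$ is the highest group of digits and $x$ consists of the other groups. Each $G(\cdot,y_i)$ is a partial evaluation of the tensorization. Its unfoldings are submatrices of those of $F$, so they have rank at most $r$.

In this way we remove the groups above $l_0$, starting from the top, and then the groups below $l_0$, starting from the bottom. After $k$ steps there are at most $r^k$ terms. In each of them the remaining factor is $F$ with all digits outside group $l_0$ fixed.
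\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
Since $\psi(x+Qh)=\psi(x\bmod Q)+\psi(\fl{x/Q}+h)$, we may assume $Q=1$. We may also assume $\delta=\delta(\psi)>0$. Let the maximum defining $\delta$ be attained at $y^*$, so that $y^*\ne1$. Write $R=b^\rho$ and fix $x$. We have to estimate $\E\,e(\Sigma)$, where
\[
\Sigma=\sum_\omega(-1)^{|\omega|}\psi(x_\omega),\qquad x_\omega=x+\sum_{i=1}^dh_i^{\omega_i},
\]
and the $\rho$ digits of each of the $2d$ variables $h_i^0,h_i^1$ are independent and uniform.

Let $\nu$ be minimal with $b^\nu>d$, and put $\ell=2\nu+2$. Choose $\fl{\rho/(\ell+1)}$ disjoint segments of $\ell+1$ consecutive digit positions in $[\rho]$. Consider the segment that starts at position $a$. Let $u\in[b^\ell]$ be such that $b^\ell$ divides $\fl{x/b^a}+u$. For $y\in\{1,y^*\}$, say that the segment is \emph{in state $y$} if the digits of the variables in this segment represent the following numbers:
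\[
h_1^0:\ u+b^\nu(b^\nu y-d+1),\qquad h_1^1:\ u+b^\nu(b^\nu y-d),\qquad h_i^0:\ b^\nu,\quad h_i^1:\ 0\quad(i\ge2).
\]
All these numbers lie in $[b^{\ell+1}]$. In state $y$ we have
\[
\fl{x_\omega/b^a}=b^\ell t_\omega+b^\nu(b^\nu y-|\omega|)+c_\omega .
\]
Here $0\le c_\omega\le d<b^\nu$ is the carry from the lower positions, and $t_\omega\in\N_0$. The numbers $c_\omega$, $t_\omega$ and $x_\omega\bmod b^a$ do not depend on $y$. The three summands occupy disjoint digit positions. So $\psi(x_\omega)-\psi(b^\nu y-|\omega|)$ does not depend on $y$.

Now $\psi(b^\nu y)=\psi(y)$, and $\psi(b^\nu y-|\omega|)=\psi(y-1)+\psi(b^\nu-|\omega|)$ for $\omega\ne0$. Since $\sum_{\omega\ne0}(-1)^{|\omega|}=-1$, the quantity $\Sigma-(\psi(y)-\psi(y-1))$ does not depend on $y$. In other words, passing from state $1$ to state $y^*$ adds $\psi(y^*)-\psi(y^*-1)-\psi(1)$ to $\Sigma$, whatever the digits outside the segment are.

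The segments are in one of the two states independently, each with probability $\pi_0=2b^{-2d(\ell+1)}$. Condition on the set of segments for which this happens, and on all digits outside them. If there are $k$ such segments, the conditional expectation of $e(\Sigma)$ has modulus $\cos(\pi\delta)^k$. Hence
\[
|\E\,e(\Sigma)|\le\big(1-\pi_0(1-\cos\pi\delta)\big)^{\fl{\rho/(\ell+1)}} .
\]
As $1-\cos\pi\delta\ge2\delta^2$, the lemma follows on taking the $2^d$-th root.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:autowindow}]
We may assume that $F$ is $1$-bounded. Fix $x$ and put $g(h)=F(x+Qh)\one_{[dR]}(h)$. An automatic sequence has only finitely many subsequences of the form $y\mapsto F(b^ay+a')$ with $a'\in[b^a]$. So on $[dR]$ we have $g(h)=F'(\fl{x/Q}+h)$, where $F'(y)=F(b^ay+a')$ with $a=O(1)$.

Let $N$ be the least power of $b$ with $N\ge dR$. The arguments $\fl{x/Q}+h$ lie in at most two intervals $uN+[N]$. As $F'$ is automatic, its piece on such an interval equals its piece on $u'N+[N]$ for some $u'=O(1)$. Thus $g$ is a sum of at most two functions, each of which is, after an affine change of variable, the restriction of $F$ to a progression in $[0,O(R)]$.

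The indicator of such a progression is an integral of linear phases, of total mass $O(\log 2R)$. The norm $U^d$ is invariant under multiplication by linear phases and under the changes of variable just mentioned. Therefore $\|g\|_{U^d}\ll R^{(d+1)/2^d-c}$ for some $c>0$.

Let $T(h)=g(h_1+\dots+h_d)$. Fixing $h^1$ in the definition of the box norm, we see that $\|T\|_\Box^{2^d}$ is bounded by an expression as on the left of \eqref{eq:box}. Extend the range of each $h_i$ to $\Z/2dR\Z$, and absorb the cut-offs $\one_{[R]}(h_i)$ into the functions $a_j$, which is possible since $d\ge2$. Now apply \eqref{eq:box} in this group. No wrap-around occurs in the resulting Gowers norm, because $g$ is supported in $[dR]$. We obtain $\|T\|_\Box^{2^d}\ll R^{-(d+1)/2^d}\|g\|_{U^d}\ll R^{-c}$.
\end{proof}

\section{Proofs for Section~\ref{sec:primes}}\label{app:B}

We write $\tau$ for the divisor function.

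\begin{proof}[Proof of Lemma~\ref{lem:vaughan}]
Let the subscripts $\le$ and $>$ denote restriction to arguments at most, and larger than, $X^{1/3}$. On $I$, Vaughan's identities \cite[Section 13.4]{IK} read
\[
\Lambda=\mu_\le*\log-\mu_\le*\Lambda_\le*1+\mu_>*(\Lambda_>*1),\qquad \mu=-\mu_\le*\mu_\le*1+\mu_>*(\mu_>*1).
\]
In the first term we write $\log k=\int_1^{2X}\one_{u<mk}\,du/u-\log m$. All terms except the last one in each identity then become averages of sums $\sum_{m\le X^{2/3}}a_m\sum_k\Phi'(mk)$, for various subintervals, with $a_m\ll L\tau(m)$. We have $\sum_{m\sim M}\tau(m)^2\ll ML^3$, and the inner sum is $O(H/M)$. By the Cauchy--Schwarz inequality and \eqref{eq:typeI}, each dyadic range contributes $O(HL^{5/2}\Delta^{1/2})$.

The last terms are sums over $X^{1/3}<m\le2X^{2/3}$ of $\mu(m)\sum_kc_k\Phi'(mk)$, with $|c_k|\le\log k$ or $|c_k|\le\tau(k)$. For $m\sim M$ only $k\le2X/M$ occur. By the Cauchy--Schwarz inequality in $k$ and \eqref{eq:typeII}, this range contributes
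\[
\ll\Big(\frac XML^3\cdot\Delta\frac{MH^2}X\Big)^{1/2}=HL^{3/2}\Delta^{1/2}.
\]
There are $O(L)$ dyadic ranges.
\end{proof}

We need a quantitative form of Kronecker's theorem, with its classical proof by positive kernels.

\begin{lemma}\label{lem:kronecker}
Let $A\ge3$ and $Z\ge1$ be integers, and let $\alpha,\beta,\theta\in\R$. Suppose that $\|u\alpha+v\beta\|\ge A^4/Z$ for all integers $u,v$ with $0<|u|\le A^3$ and $|v|\le A^3$. Then there is an integer $|z|<Z$ with $\|z\alpha-\theta\|\le1/A$ and $\|z\beta\|\le1/A$.
\end{lemma}
\begin{proof}
Let $U=A^3$ and $K(y)=\cos^{2U}(\pi y)=\sum_{|u|\le U}c_ue(uy)$. The $c_u$ are positive, their sum is one, and $c_0\ge1/(2U+1)$. The weights $w(z)=Z^{-1}\max\{0,1-|z|/Z\}$ have sum one, and $\hat w(y)=\sum_zw(z)e(zy)$ satisfies $0\le\hat w(y)\le(2Z\|y\|)^{-2}$. In the expansion
\[
\sum_zw(z)K(z\alpha-\theta)K(z\beta)=\sum_{u,v}c_uc_v\,e(-u\theta)\,\hat w(u\alpha+v\beta),
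\]
the terms with $u=0$ are non-negative. So the sum is at least $c_0^2-\frac14A^{-8}\ge\frac1{12}A^{-6}>e^{-4A}$. On the other hand, $K\le1$, and $K(y)\le(1-4\|y\|^2)^U\le e^{-4A}$ for $\|y\|>1/A$. So some $z$ in the support of $w$ satisfies both inequalities.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:admissible}]
Put $A=R^3$, $U=R^9$, $V=R^{28}$ and $\eta=A^4/Z$. We have $Z\ge X^{0.08}$ and $VP_0\le X^{0.012}$. Hence
\begin{equation}\label{eq:eta}
2\eta<P_0^{-3}\qquad\text{and}\qquad VP_0<Z.
\end{equation}
Call a block $j\ge1$ \emph{far} if $P_j/P_0$ has height larger than $V$, and \emph{near} otherwise. By \eqref{eq:height} and \eqref{eq:sizes}, all near blocks are in base $b$.

\emph{Far blocks.} We claim that
\begin{equation}\label{eq:far}
\Big\|\frac u{P_0}+\frac v{P_j}\Big\|\ge P_0^{-3}\qquad\text{for integers } 0<|u|\le V,\ |v|\le V .
\end{equation}
Write $\xi=u/P_0+v/P_j$. If $P_j\ge2VP_0$, then $1/(2P_0)\le|\xi|\le1/2$, and the claim holds. Otherwise $\xi$ has denominator at most $P_0P_j\le P_0^3$, and it suffices to show that $\xi\notin\Z$. If $\xi=0$, then $P_j/P_0=-v/u$ has height at most $V$, which is excluded. If $\xi$ is a non-zero integer, then $|v|/P_j\ge1/2$, so $P_j\le2V$. Also $P_0$ divides $uP_j$. This is impossible, since $0<|u|P_j\le2V^2<P_0$. This proves \eqref{eq:far}.

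Apply Lemma~\ref{lem:kronecker} with $\alpha=m/P_0$, $\beta=m/P_j$ and $\theta=Qh/P_0$. It gives the required $z$ for all $h$, unless $\|m\xi\|<\eta$ for some $\xi$ as above with $0<|u|\le U$ and $|v|\le U$. Fix such a $\xi$. By \eqref{eq:eta} and \eqref{eq:far}, two integer solutions $m$ of $\|m\xi\|<\eta$ differ by more than $V/U$. As $0$ is a solution, at most $2MU/V$ solutions lie in $[1,2M]$. In total we exclude $O(MU^3/V)=O(M/R)$ values of $m$.

\emph{Near blocks.} Here $P_j$ divides $VP_0$ and $P_j\ge P_0/V$. The number of $m\le2M$ with $\gcd(m,VP_0)>\sqrt Q$ is at most $2M\tau(VP_0)/\sqrt Q\ll M/R$. For every other $m$ and each $h\in[R]$, there is $0\le z<VP_0<Z$ with
\[
mz\equiv Qh+y\pmod{VP_0},\qquad 0\le y<\sqrt Q .
\]
Since $\sqrt Q\le Q/R$, the integer $mz-Qh$ is $0$-null. If $B_j\ge P_0$, then $Qh+y\le QR\le B_j/R$. If $P_j\le Q$, then $P_j$ divides $Qh$, and $y<\sqrt Q\le P_0/(VR^3)\le B_j/R$ by \eqref{eq:sizes}. In both cases $mz$ is $j$-null. This proves the first assertion.

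\emph{Pairs.} There are $O(MM'/R)$ pairs with \eqref{eq:close} for which $m$ is not admissible. For the remaining conditions, apply Lemma~\ref{lem:kronecker} with $\alpha=m/P_0$, $\beta=m'/P_j$ and $\theta=Qh/P_0$. It gives the required $z$ unless
\[
\Big\|\frac{um}{P_0}+\frac{vm'}{P_j}\Big\|<\eta\qquad\text{for some } 0\le j\le J,\ 0<|u|\le U,\ |v|\le U.
\]
Fix $m',j,u,v$. Since $2\eta<1/P_0$, this inequality determines $um$ modulo $P_0$. So $m$ lies in one residue class to a modulus at least $P_0/U$. As $M'\ge X^{1/12}>P_0$, this leaves $O(M'U/P_0)$ values of $m$ with \eqref{eq:close}. In total we exclude $O(MM'U^3/P_0)=O(MM'/R)$ further pairs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
We may assume that $I'$ is not empty. Let $I^+$ be the set of integers within $H/2$ of $I$. Call $x\in I^+$ \emph{bad} if one of the following holds.
\begin{enumerate}
\item[(a)] $x$ lies within $dH/R$ of an endpoint of $I'$.
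\item[(b)] $\fl{(x+y)/B_j}\ne\fl{x/B_j}$ for some $0\le j\le J$ and some integer $|y|\le dB_j/R$.
\item[(c)] $\fl{x/Q}\bmod R^2\ge R^2-dR$.
\end{enumerate}
For each $j$, the condition in (b) is periodic, with period at most $H$ and density $O(1/R)$. The same is true of (c). So there are $O(H/R)$ bad integers. Let $N(m)$ be the number of bad multiples of $m$. As $\tau(x)\ll R^{1/2}$ on $I^+$, we have $\sum_mN(m)\ll HR^{-1/2}$.

Let $(m,m')$ be admissible. The sum to be estimated is
\[
S=\sum_kW(k)\,e(\tilde\varphi(k))\,\phi_0(mk)\prod_{i=1}^df_i(k),
\]
where $W(k)=\one_{I'}(mk)\one_{I'}(m'k)$ and $\tilde\varphi(k)=\varphi(mk)-\varphi(m'k)$. The functions $f_1,\dots,f_{2J+1}$ are $\phi_j(mk)$ for $1\le j\le J$ and $\overline{\phi_j(m'k)}$ for $0\le j\le J$. The remaining $f_i$ equal one.

For $i\le2J+1$ and $h\in[R]$, let $z_i(h)$ be the shift that admissibility provides for the factor $f_i$. For larger $i$, put $z_i=z_1$. Fix $h\in[R]^d$ and let $z=\sum_iz_i(h_i)$. Then $|mz|,|m'z|\le dH/R$.

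Suppose that $W(k)\ne0$ and that neither $mk$ nor $m'k$ is bad. Then $f_i(k)=f_i(k-z_i(h_i))$ for all $i$, by (b). We make this replacement for all $k$, and then substitute $k+z$ for $k$. This gives
\[
S=\sum_kW(k+z)\,e(\tilde\varphi(k+z))\,\phi_0(mk+mz)\prod_{i=1}^df_i\Big(k+\sum_{l\ne i}z_l(h_l)\Big)+O\big(N(m)+N(m')\big).
\]
If $W(k)$ or $W(k+z)$ is non-zero, then $mk,m'k\in I^+$. Suppose again that neither is bad. Then $W(k+z)=W(k)$ by (a). Moreover $mz\equiv Q(h_1+\dots+h_d)+y\pmod{P_0}$ with $|y|\le dQ/R$. By (b) and (c),
\[
\phi_0(mk+mz)=F_1\big(x_k+Q(h_1+\dots+h_d)\big),\qquad x_k=x^*+Q\big(\fl{mk/Q}\bmod R^2\big).
\]
We make these replacements as well and average over $h$. Up to $O(N(m)+N(m'))$, the sum $S$ equals
\[
\sum_kW(k)\ \E_{h\in[R]^d}\,F_1\big(x_k+Q(h_1+\dots+h_d)\big)\,e\Big(\tilde\varphi\Big(k+\sum_lz_l(h_l)\Big)\Big)\prod_{i=1}^df_i\Big(k+\sum_{l\ne i}z_l(h_l)\Big).
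\]
The $i$-th factor of the last product does not depend on $h_i$. Expanding the polynomial $\tilde\varphi$, we see that the exponential is a product of unimodular functions, each depending on at most $D<d$ of the $h_l$. By \eqref{eq:box}, the average over $h$ has modulus at most $\Omega$. Since $\sum_kW(k)\ll H/M$, the second estimate follows.

The first estimate is proved in the same way, with all terms involving $m'$ omitted.
\end{proof}

\section{Proofs for Section~\ref{sec:collisions}}\label{app:C}

We use three classical results.
\begin{enumerate}
\item[(H)] For $\epsilon>0$ and $y^{7/12+\epsilon}\le h\le y$, we have $\sum_{y<x\le y+h}\Lambda(x)=h+O_\epsilon\big(h\exp(-(\log y)^{1/6})\big)$. This is Huxley's theorem \cite{Hux}, with the error term that comes from the Vinogradov--Korobov zero-free region; see \cite{Ram}.
\item[(V)] Let $S(y)=y-\fl y-\frac12$. For each $N\in\N$ there are real trigonometric polynomials $S_N,K_N$ of degree at most $N$ with $|S-S_N|\le K_N$. The coefficients of $K_N$ are $O(1/N)$. The $h$-th coefficient of $S_N$ is $O(1/|h|)$, and its constant term is zero \cite{Vaa}.
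\item[(B)] Let $A,A'\ge3$, and let $h,h',j,j'$ be integers with $0<|h|,|h'|\le A$ and $0\le j,j'\le A'$. Then $|1-h'2^j/(h3^{j'})|$ is either zero or at least $\exp(-C\log A\log A')$, where $C$ is an absolute constant \cite{BW}.
\end{enumerate}
The $j$-th digit of $x$ in base $b$ satisfies
\begin{equation}\label{eq:saw}
\varepsilon_{b,j}(x)-\tfrac{b-1}2=b\,S(x/b^{j+1})-S(x/b^j).
\end{equation}

\begin{lemma}\label{lem:smallfreq}
Let $\epsilon>0$, $H\ge X^{19/24+\epsilon}$ and $|\xi|\le\exp(-L^{1/5})$. Then
\[
\sum_{x\in I}(\Lambda(x)-1)\,e(\xi x)\ll_\epsilon H\exp(-L^{1/7}).
\]
\end{lemma}
\begin{proof}
We may assume $\xi\ge0$. If $\xi\le X^{-7/12-\epsilon}$, cut $I$ into intervals of length $\asymp X^{7/12+\epsilon/2}$. On each of them $e(\xi x)$ varies by $O(X^{-\epsilon/2})$, and (H) applies.

Now let $\xi>X^{-7/12-\epsilon}$. Then $\sum_{x\in I}e(\xi x)\ll1/\xi$ is negligible. For $N,K\ge1$ we have
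\[
\sum_{1\le n\le N}\min\{K,\|n\xi\|^{-1}\}\ll(NK\xi+N+1/\xi)L .
\]
Indeed, the terms with $n\le1/(2\xi)$ contribute $O(L/\xi)$. The others fall into $O(N\xi)$ intervals of length $1/\xi$, and each of these contributes $O(K+L/\xi)$.

Take $\Phi(x)=e(\xi x)$ in Lemma~\ref{lem:vaughan} and sum the geometric series over $k$. The left side of \eqref{eq:typeI} is $\ll(H\xi+M+1/\xi)L$. By \eqref{eq:close}, the left side of \eqref{eq:typeII} is $\ll H+(M'H\xi+MM'+M/\xi)L$. Both conditions therefore hold with
\[
\Delta\ll L\Big(\xi+X^{-1/12}+\frac X{\xi H^2}\Big)\ll L\exp(-L^{1/5}),
\]
where we used $\xi H^2\ge X^{1+\epsilon}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:llt}]
Write $\E$ for the average over $I$, and $\E_\Lambda g=\E(\Lambda g)$. Put
\[
\chi(\alpha)=\E_\Lambda\, e\big(\alpha(s_2-s_3-\mathfrak m)\big),\qquad \alpha_0=L^{-1/2}\log L .
\]
The quantity to be evaluated is $\int_{-1/2}^{1/2}\chi(\alpha)e(-\alpha(v-\mathfrak m))\,d\alpha$. For $\alpha_0\le|\alpha|\le\frac12$ we have $\delta(\alpha s_2)=|\alpha|$, and Theorem~\ref{thm:additive} gives $\chi(\alpha)\ll L^4\exp(-c\log^2L)\ll1/L$. Since $\sigma^2\asymp L$, it remains to prove that
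\begin{equation}\label{eq:gauss}
\chi(\alpha)=\exp(-2\pi^2\alpha^2\sigma^2)+O(L^{-1/50})\qquad\text{for }|\alpha|\le\alpha_0 .
\end{equation}

\emph{Step 1: discarding the extreme digits.} Let $T$ be the sum of the centred binary digits minus the sum of the centred ternary digits, over the positions $j$ with
\begin{equation}\label{eq:range}
L^{1/4}\le j\log b\le\log H-2L^{1/4}.
\end{equation}
As $I$ is aligned, $s_2-s_3-\mathfrak m=T+O(L^{1/4})$ on $I$. Also $\E_\Lambda1\ll1$. Hence $\chi(\alpha)=\E_\Lambda e(\alpha T)+O(L^{-1/5})$.

For uniform $x\in I$ and each single base, the joint law of the digits in \eqref{eq:range} is at most twice the uniform law. So the usual moment bound for sums of bounded independent variables, applied to each base, gives
\begin{equation}\label{eq:moments}
(\E|T|^k)^{1/k}\ll\sqrt{kL}\qquad(k\ge2).
\end{equation}

\emph{Step 2: from primes to integers.} By \eqref{eq:saw}, $T$ is a linear combination, with bounded coefficients, of $O(L)$ functions $S(x/q)$ with $\exp(L^{1/4})\le q\le3H\exp(-2L^{1/4})$. Let $N=\fl{\exp(L^{1/10})}$, and let $\tilde T$ be obtained by replacing $S$ with $S_N$.

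For $0<|h|\le N$ we have $\E\,e(hx/q)\ll q/H$. By Lemma~\ref{lem:smallfreq}, we also have $\E_\Lambda e(hx/q)\ll\exp(-L^{1/7})$. So (V) gives
\[
\E|T-\tilde T|+\E_\Lambda|T-\tilde T|\ll L/N .
\]
Put $k=2\lceil\log^3L\rceil$. As $T-\tilde T=O(L)$, we get $\E|T-\tilde T|^k\le1$. Hence \eqref{eq:moments} holds for $\tilde T$ with this $k$.

For $l\le k$, the frequencies of $\tilde T^l$ have modulus at most $kN\exp(-L^{1/4})\le\exp(-L^{1/5})$, and the moduli of its coefficients sum to at most $L^{2k}$. By Lemma~\ref{lem:smallfreq},
\[
\E_\Lambda\tilde T^l=\E\,\tilde T^l+O(1/L)\qquad(0\le l\le k).
\]
The function $e(\alpha\tilde T)$ differs from its Taylor polynomial of degree $k-1$ by at most $(2\pi\alpha\tilde T)^k/k!$. Under both $\E$ and $\E_\Lambda$, the mean of this remainder is at most $(C\alpha_0\sqrt{L/k})^k+O(1/L)\ll1/L$. We conclude that
\[
\E_\Lambda e(\alpha T)=\E\,e(\alpha T)+O(1/L).
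\]

\emph{Step 3: the integers.} We may now let $x$ be uniform in a real interval of length $H$, since the digits of $x$ and $\fl x$ in \eqref{eq:range} agree. Divide the range \eqref{eq:range} of $j\log b$ alternately into long pieces of length $L^{1/10}$ and short pieces of length $L^{1/20}$. The last piece may be incomplete. Write $T=T_1+\dots+T_n+T'$, where $T_1,\dots,T_n$ come from the long pieces, listed from the top down, and $T'$ comes from the short ones. Then $n\ll L^{9/10}$ and $T_i\ll L^{1/10}$. As in \eqref{eq:moments}, $\E\,T'^2\ll L^{19/20}$. So omitting $T'$ changes $\E\,e(\alpha T)$ by $O(L^{-1/50})$.

Fix $i$, let $u$ be the upper end of the $i$-th long piece, and put $Y=\exp(\frac12L^{1/20})$. Cut the range of $x$ into equal intervals $\mathcal J$ of length $\asymp e^uY$. The sum $T_1+\dots+T_{i-1}$ can jump only at the multiples of one power of $2$ and one power of $3$, both between $e^uY^2$ and $H$. It is therefore constant on all but a proportion $O(1/Y)$ of the intervals $\mathcal J$.

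On any $\mathcal J$, the digits of the $i$-th piece in a single base are uniform and independent, up to $O(1/Y)$ in total variation. To compare the two bases, we claim that
\begin{equation}\label{eq:cov}
\E_{\mathcal J}\,S(x/2^j)\,S(x/3^{j'})\ll L^{-3}\qquad\text{for }\exp(L^{1/4})\le2^j,3^{j'}\le3e^u .
\end{equation}
Replace $S$ by its Fourier sum of degree $\fl{L^6}$. The error is $O(L^{-3})$ in quadratic mean on $\mathcal J$. The resulting frequencies $h/2^j-h'/3^{j'}$ are non-zero, because $3^{j'}>L^6$. By (B), they have modulus $\gg e^{-u}\exp(-C\log^2L)$. So each exponential has mean $O(\exp(C\log^2L)/Y)$ on $\mathcal J$, and \eqref{eq:cov} follows.

Let $\sigma_i^2$ be the sum of the variances of the digits in the $i$-th piece, counting $1/4$ for a binary digit and $2/3$ for a ternary one. By \eqref{eq:saw} and \eqref{eq:cov}, $\E_{\mathcal J}T_i\ll L^{-2}$ and $\E_{\mathcal J}T_i^2=\sigma_i^2+O(L^{-2})$. Taylor expansion gives
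\[
\E_{\mathcal J}\,e(\alpha T_i)=\exp(-2\pi^2\alpha^2\sigma_i^2)+O\big(\alpha_0^3L^{3/10}\big).
\]
Averaging over $\mathcal J$, we get
\[
\E\,e\big(\alpha(T_1+\dots+T_i)\big)=\exp(-2\pi^2\alpha^2\sigma_i^2)\;\E\,e\big(\alpha(T_1+\dots+T_{i-1})\big)+O\big(\alpha_0^3L^{3/10}\big).
\]
The errors for $i=1,\dots,n$ add up to $O(L^{-1/4})$. Finally, $\sum_i\sigma_i^2=\sigma^2+O(L^{19/20})$. This proves \eqref{eq:gauss}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:interval}]
Choose a power $G$ of $3$ so large that
\[
c_0:=\frac1{2\log2}-\frac\theta{\log3}-\frac1{\log G}>0 .
\]
Let $X=G^n$ and $x_0=X+\sum_{i<n}\zeta_iG^i$, where the $\zeta_i\in\{0,1\}$ are independent and uniform. In this proof, $\E$ refers to the $\zeta_i$.

\emph{Binary digits of $x_0$.} Fix integers $h\ne0$ and $k\ge1$. Let $u_j$ be the fractional part of $-j\log2/\log G$. For all but $O_{k,G}(1)$ of the indices $0\le j\le L/\log2$,
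\[
|\E\,e(hx_0/2^j)|=\prod_{i<n}|\cos(\pi hG^i/2^j)|\le\Pi_k(u_j),\qquad \Pi_k(u):=\prod_{i<k}|\cos(\pi hG^{i+u})| .
\]
The sequence $(u_j)$ is equidistributed in $[0,1)$. Moreover $\int_0^1\Pi_k\to0$ as $k\to\infty$, by dominated convergence, because $\|G^iy\|$ does not tend to zero for irrational $y$. Hence $\sum_j|\E\,e(hx_0/2^j)|=o(L)$ for each $h\ne0$. By (V) and \eqref{eq:saw},
\begin{equation}\label{eq:typical}
\sum_{j\le L/\log2}\big|\E\,\varepsilon_{2,j}(x_0)-\tfrac12\big|=o(L).
\end{equation}
For $0\le u\le L$, put $n_b=\fl{u/\log b}$ and
\[
\mathfrak m(u)=s_2\big(\fl{x_0/2^{n_2}}\big)+\frac{n_2}2-s_3\big(\fl{x_0/3^{n_3}}\big)-n_3 .
\]
We have $s_3(x_0)\le n+1$, so \eqref{eq:typical} gives $\E\,\mathfrak m(\theta L)\ge(c_0-o(1))L$. Since $\mathfrak m(\theta L)=O(L)$, the event $\mathfrak m(\theta L)>0$ has probability $\gg1$.

\emph{Distance from dyadic points.} Let $Y=\exp(L^{1/5})$ and $X^{1/2}\le2^j\le X$. Condition on the $\zeta_i$ with $G^{i+1}>2^j$. Then $x_0$ ranges over an interval of length less than $2^j$. This interval meets at most two components of the set $\{y:\|y/2^j\|\le1/Y\}$. Two possible values of $x_0$ in the same component share all $\zeta_i$ with $G^i>4\cdot2^j/Y$. So the probability that $\|x_0/2^j\|\le1/Y$ is $O(2^{-\log Y/\log G})=o(1/L)$.

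We can therefore fix $x_0$ such that $\mathfrak m(\theta L)>0$ and $\|x_0/2^j\|>1/Y$ for all these $j$.

\emph{The interval.} We have $\mathfrak m(L)=\big(\frac1{2\log2}-\frac1{\log3}\big)L+O(1)<0$, and the jumps of the step function $\mathfrak m(u)$ have size at most $3/2$. So $|\mathfrak m(u)|\le2$ for some $u\in[\theta L,L]$. For this $u$, put $H=\fl{e^u/(10Y)}$ and $I=(x_0,x_0+H]$.

Since $X\le x_0\le3X/2$, we have $I\subset(X,2X]$. The quotient $\fl{x/2^{n_2}}$ equals $\fl{x_0/2^{n_2}}$ on $I$, because $\|x_0/2^{n_2}\|>1/Y$ and $H<2^{n_2}/Y$. The quotient $\fl{x/3^{n_3}}$ equals $\fl{x_0/3^{n_3}}$ on $I$, because $x_0\bmod3^{n_3}<3^{n_3}/2$ and $H<3^{n_3}/2$. Finally, $n_b\log b-\log H=O(L^{1/5})$. Thus $I$ is aligned, with $\mathfrak m=\mathfrak m(u)$ and $H\ge X^{\theta-o(1)}$.
\end{proof}

\end{document}
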